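\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\Re}{\mathrm{Re}\,}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cN}{{\mathcal N}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Small-scale mass of Neumann eigenfunctions]{Small-scale mass estimates for Neumann eigenfunctions: convex and rough domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi_\lambda$ be an $L^2$-normalized Neumann eigenfunction of a bounded domain $\Omega\subset\R^n$, with eigenvalue $\lambda^2$. We prove the sharp bound
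$$\|\phi_\lambda\|^2_{L^2(B(x_0,r)\cap\Omega)}\le Cr,\qquad x_0\in\overline\Omega,\quad r\ge\lambda^{-1},$$
for Lipschitz planar domains of finite total curvature, in particular for \emph{every} convex planar domain. In all dimensions we prove it for curvilinear polyhedra and for $C^{1,\alpha}$ domains with $\alpha\ge1/\sqrt2$. The bound $\|\phi_\lambda\|_\infty=O(\lambda^{(n-1)/2})$ follows. In contrast, for each $\alpha<2/3$ we construct a planar $C^{1,\alpha}$ domain on which a sequence of Neumann eigenfunctions concentrates all of its mass at one point.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks how regular a boundary must be to keep Neumann eigenfunctions from concentrating in small balls. Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain with outward unit normal $\nu$. For $n=2$, we say that $\Omega$ has \emph{finite total curvature} if $\nu$ has bounded variation along $\p\Omega$. This class contains all piecewise $C^{1,1}$ Lipschitz domains and all convex domains, even those with a dense set of corners. For any $n$, we call $\Omega$ a \emph{curvilinear polyhedron} if each $p\in\p\Omega$ has a neighbourhood $U$ and a $C^{1,1}$ diffeomorphism $\Psi:U\to B(0,1)$, with $\Psi(p)=0$, that maps $\p\Omega\cap U$ into a finite union of hyperplanes through $0$.

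We write eigenvalues as $\lambda^2=h^{-2}$ and normalized eigenfunctions as $\phi_h$. On a closed manifold, Sogge \cite{So2} observed the \emph{non-concentration} bound
\begin{equation}\label{E:nc}
\|\phi_h\|^2_{L^2(B(p_0,r))}=O(r),\qquad r\ge h.
\end{equation}
Christianson and Toth \cite{CT1} proved \eqref{E:nc} for Neumann eigenfunctions of piecewise $C^\infty$ convex planar domains, at each fixed point and for $r=h^\delta$ with $\delta<1$. In \cite{CT2} they reached $r\ge Ch$ on manifolds of dimension $n\ge3$ with $C^\infty$ boundary. The related sup-norm bound is due to Grieser \cite{Gr} for smooth boundaries (see also \cite{So1}), and to Blair, Ford and Marzuola \cite{BFM} for planar polygons with straight sides.

Our first result includes the endpoint $\delta=1$, is uniform in the centre, and requires neither convexity nor piecewise smoothness.

\begin{theorem}\label{T:main}
Let $\Omega\subset\R^n$ be a bounded Lipschitz domain satisfying one of the following:
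\begin{enumerate}
\item[(a)] $n=2$ and $\Omega$ has finite total curvature;
\item[(b)] $\Omega$ is a curvilinear polyhedron;
\item[(c)] $\p\Omega$ is of class $C^{1,\alpha}$ with $\alpha\ge1/\sqrt2$.
\end{enumerate}
There is $C=C(\Omega)$ such that for $0<h\le1$, $r\ge h$, $p_0\in\overline\Omega$, and every $u$ in the domain of the Neumann Laplacian,
$$\int_{B(p_0,r)\cap\Omega}\big(|u|^2+|h\nabla u|^2\big)\le Cr\Big(\|u\|_{L^2(\Omega)}^2+h^{-2}\|(h^2\Delta+1)u\|_{L^2(\Omega)}^2\Big).$$
In particular, Neumann eigenfunctions satisfy \eqref{E:nc}.
\end{theorem}

\begin{corollary}\label{C:sup}
Let $\Omega$ be as in Theorem \ref{T:main} and $\lambda\ge1$. If $u$ is a linear combination of Neumann eigenfunctions with frequencies in $[\lambda,\lambda+1]$, then $\|u\|_{L^\infty}\le C\lambda^{(n-1)/2}\|u\|_{L^2}$.
\end{corollary}

One would like \eqref{E:nc} to hold on every Lipschitz domain, as it does for Dirichlet eigenfunctions (Remark \ref{R:dir}). Our second result shows that this is false.

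\begin{theorem}\label{T:counter}
Let $0\le\alpha<2/3$. There are a bounded $C^{1,\alpha}$ domain $\Omega\subset\R^2$ (of class $C^1$ if $\alpha=0$), smooth except at one boundary point $p_0$, and normalized Neumann eigenfunctions $\phi_{h_k}$ with $h_k\to0$, such that
$$\|\phi_{h_k}\|_{L^2(B(p_0,h_k^\delta)\cap\Omega)}\longrightarrow1\qquad\text{for every }\ 0<\delta<\frac{2-3\alpha}{2+\alpha}.$$
\end{theorem}

\begin{remark}
Theorem \ref{T:main} and Corollary \ref{C:sup} are sharp. The radial eigenfunctions of a ball or a circular sector have mass comparable to $r$ in $B(0,r)$ for all $h\le r\le1$, and have size $h^{(1-n)/2}$ at the origin.
\end{remark}

\begin{remark}
On the $C^1$ domain of Theorem \ref{T:counter}, the estimate of \cite{CT1} fails for every $\delta\in(0,1)$. For $\alpha<2/7$ one can take $\delta>1/2$, so the bound $\|\phi_h\|_\infty=O(h^{-1/2})$ fails as well.
\end{remark}

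\begin{remark}
The critical H\"older exponent for \eqref{E:nc} in the plane thus lies in $[2/3,1/\sqrt2]$, an interval of length about $0.04$. We do not determine it. We also leave open the case of arbitrary convex domains in dimension $n\ge3$.
\end{remark}

\begin{remark}
As in \cite{CT1}, the proof of Theorem \ref{T:main} is stationary and rests on a Rellich identity. The radial multiplier is Morawetz's \cite{Mo}, and the supremum $M$ below is the Morrey--Campanato norm used by Perthame and Vega \cite{PV}. The main new steps are the boundary estimates in Lemmas \ref{L:force} and \ref{L:dual}. The trapped waves behind Theorem \ref{T:counter} are localized versions of the Rayleigh--Bloch waves on a periodic grating \cite{PE}. We pass from quasimodes to eigenfunctions by varying a parameter, following an idea of Hassell \cite{Ha} and Gomes--Hassell \cite{GH}.
\end{remark}

\section{Non-concentration in shrinking balls}

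We first describe the idea. The radial multiplier bounds the mass near a point $p$, up to a boundary integral of $L=u^2-|h\nabla u|^2$, which we regard as a pressure on the wall. The pressure has no sign and is not bounded in $L^1(\p\Omega)$ uniformly in $h$. In case (a), a single corner obstructs the usual remedy, which is to make the multiplier tangent to the boundary, and there may be corners everywhere. Instead we integrate by parts along the boundary. This bounds the error by the curvature near $p$ times the largest force exerted on an arc. That force is in turn controlled by the positive terms in the multiplier identity, and the two estimates close. In case (b) there are enough tangent fields. In case (c) we show that $L$ is bounded in the dual of $C^\alpha(\p\Omega)$.

\subsection{Notation and preliminaries}

We may assume that $u$ is real and that
$$-h^2\Delta u-u=hf,\qquad \|u\|^2_{L^2}+\|f\|^2_{L^2}\le1.$$
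Put
$$e=u^2+|h\nabla u|^2,\qquad L=u^2-|h\nabla u|^2,\qquad T=2h^2\nabla u\otimes\nabla u+L\,I,$$
and $E(p,r)=\int_{B(p,r)\cap\Omega}e$. Then $\int_\Omega e\le3$, so the theorem is trivial unless $h$ is small. Fix a smooth non-increasing function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

Testing the equation against $gu$, with $g$ Lipschitz, gives
\begin{equation}\label{E:G}
\int_\Omega gL=h\int_\Omega u\,h\nabla u\cdot\nabla g-h\int_\Omega gfu.
\end{equation}
Next, $\dv T=-2hf\nabla u$ in $\Omega$ and $T\nu=L\nu$ on $\p\Omega$. So for Lipschitz vector fields $X$ we have the Rellich identity
\begin{equation}\label{E:R}
\int_\Omega T:DX=\int_{\p\Omega}L\,X\cdot\nu\,dS+2\int_\Omega f\,X\cdot h\nabla u.
\end{equation}
This is valid on any Lipschitz domain, with $L\in L^1(\p\Omega)$. Indeed, $u$ is the sum of an $H^2(\R^n)$ function and a harmonic function with Neumann data in $L^2(\p\Omega)$. The gradient of the latter has non-tangential limits and a non-tangential maximal function in $L^2(\p\Omega)$ \cite{JK,Ve}, so one can integrate over inner approximating domains and pass to the limit. In particular,
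\begin{equation}\label{E:crude}
\Big|\int_{\p\Omega}L\,X\cdot\nu\,dS\Big|\le C\int_\Omega|DX|\,e+C\sup|X|.
\end{equation}

Let $K\ge1$ be a large constant to be chosen, and set
$$t=Kh,\qquad M=\sup\{E(p,r)/r:\ p\in\R^n,\ r\ge t\}<\infty.$$
Constants $C$ never depend on $h$, $u$ or $K$. It suffices to bound $M$ for one fixed $K$, since $E(p,r)\le E(p,t)\le KMr$ when $h\le r\le t$.

Given a centre $p$, let $z$ be the position vector from $p$, let $\langle z\rangle_r=(r^2+|z|^2)^{1/2}$, and let $\Pi$ be the orthogonal projection onto $z^\perp$. For $r\ge t$, summing over dyadic annuli gives $\int_\Omega e\langle z\rangle_r^{-2}\le CM/r$. Hence, by \eqref{E:G},
\begin{equation}\label{E:Lsmall}
|g|\le C\langle z\rangle_r^{-1},\quad|\nabla g|\le C\langle z\rangle_r^{-2}\quad\Longrightarrow\quad\Big|\int_\Omega gL\Big|\le\frac{C(M+1)}K.
\end{equation}
For $t\le r\le R$ let $m=\chi(|z|/R)/\langle z\rangle_r$. Note that $|m|\le|z|^{-1}$ and $|\nabla m|\le C|z|^{-2}$. Define
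$$\cI(p,R)=\sup_{t\le r\le R}\Big|\int_{\p\Omega}L\,m\,z\cdot\nu\,dS\Big|,\qquad \cA(p,R)=\int_{\Omega\cap\{t\le|z|\le R\}}\frac{|\Pi h\nabla u|^2}{|z|}.$$
Both are taken to be zero if $R<t$.

\begin{lemma}\label{L:mor}
Let $p\in\R^n$, $R>0$, $r\ge t$ and $r'=\max(r,R)$. Then
\begin{equation}\label{E:mor}
\frac{E(p,r)}r\le C\Big(1+\frac MK+\frac{E(p,2r')}{r'}+\cI(p,R)\Big).
\end{equation}
If $R\ge t$, then $\cA(p,R)$ is bounded by the right side with $r'=R$. Moreover,
\begin{equation}\label{E:interior}
M\le C\Big(1+\frac MK+\sup_{p\in\p\Omega,\ r\ge t}\frac{E(p,r)}r\Big).
\end{equation}
\end{lemma}

\begin{proof}
If $r>R$, then \eqref{E:mor} is trivial. Otherwise take $X=mz$ in \eqref{E:R}. We have $D(z/\langle z\rangle_r)=(r^2I+|z|^2\Pi)/\langle z\rangle_r^3$ and $2|h\nabla u|^2=e-L$. Therefore
$$T:DX=\chi(|z|/R)\,\frac{r^2e+2|z|^2|\Pi h\nabla u|^2}{\langle z\rangle_r^3}+(n-1)mL+O(R^{-1})\,e\,\mathbf 1_{|z|\le2R}.$$
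The term $mL$ is handled by \eqref{E:Lsmall}. This proves \eqref{E:mor}, and the choice $r=t$ gives the bound on $\cA$.

For $p\notin\p\Omega$, take $R=\frac12\dist(p,\p\Omega)$. Then $\cI(p,R)=0$, and $B(p,2r')\subset B(p',4r')$ for a nearest boundary point $p'$. This gives \eqref{E:interior}.
\end{proof}

\begin{remark}\label{R:dir}
Under Dirichlet conditions, the boundary density $L$ in \eqref{E:R} is replaced by $|h\p_\nu u|^2\ge0$. A fixed transversal field shows that its integral is $O(1)$, so $\cI=O(1)$. Taking $R=1$ and $K$ large in \eqref{E:mor} then bounds $M$ on every Lipschitz domain. This is the classical Rellich--Morawetz argument.
\end{remark}

\subsection{The finite curvature case: Proof of Theorem \ref{T:main}(a)}

There are $r_0\in(0,1]$ and $\Lambda\ge1$ with the following property. After a rigid motion taking any given boundary point to $0$, the domain coincides in $B(0,r_0)$ with $\{y>\varphi(x)\}$, where $1+\varphi'^2\le\Lambda^2$. In such a chart $\nu\,dS=(\varphi',-1)\,dx$. In this subsection, constants $C$ depend only on $\Lambda$.

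Let $\kappa=|d\nu|$, a finite measure on $\p\Omega$. In a chart, $|d\varphi'|\le C\kappa$. Let $\epsilon>0$ be a small constant to be chosen, and let $\cC$ be the finite set of corners $c$ with $\kappa(\{c\})\ge\epsilon$. By compactness there is $R_0\le r_0/(20\Lambda^2)$ such that every ball $B$ of radius $20\Lambda^2R_0$ contains at most one point of $\cC$ and has $\kappa(B\setminus\cC)\le\epsilon$. We may assume $t\le R_0$. For $p\in\p\Omega$ put
$$R(p)=\min\Big(R_0,\ \frac{\dist(p,\cC\setminus\{p\})}{4\Lambda}\Big).$$
Thus $R(c)=R_0$ for $c\in\cC$. For an arc $\Gamma\subset\p\Omega$, define the force $F(\Gamma)=\int_\Gamma L\nu\,dS\in\R^2$. Finally, set
$$N=\sup\{|F(\Gamma)|:\ \operatorname{diam}\Gamma\le2\Lambda R_0\}<\infty,\qquad W=\frac1{R_0}+\frac MK+\epsilon N.$$

\subsubsection{Estimating the mass by the force}
We claim that
\begin{equation}\label{E:Ismall}
\cI(p,R(p))\le C\epsilon N,\qquad p\in\p\Omega.
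\end{equation}
Work in the chart at $p$, with $R=R(p)$. The integral to be bounded is $\int mwL\,dx$, where $w=x\varphi'-\varphi$. We have $dw=x\,d\varphi'$ and $w(0\pm)=0$. Along the graph, $|m|\le|x|^{-1}$ and $|dm/dx|\le Cx^{-2}$, and $m=0$ for $|x|\ge2R$. By Fubini's theorem, the total variation of $mw$ is at most
$$\int_{0<|s|\le2R}\Big(1+C|s|\int_{|s|}^\infty\frac{dx}{x^2}\Big)|d\varphi'(s)|\le C\epsilon.$$
Here we used that this part of the boundary meets $\cC$ at most in $p$, and that an atom at $p$ does not contribute. On the other hand, $|\int_0^xL\,dx|\le N$ for $|x|\le2R$, since this integral is a component of a force. Integrating by parts proves \eqref{E:Ismall}.

If $R(p)=R_0$, Lemma \ref{L:mor} now gives $E(p,r)/r\le CW$ for all $r\ge t$. This covers the points of $\cC$. For any other $p\in\p\Omega$ there is $c\in\cC$ with $|p-c|=4\Lambda R(p)$. Then $B(p,2r')\subset B(c,6\Lambda r')$, so Lemma \ref{L:mor} gives the same bound at $p$. Using also \eqref{E:interior}, we obtain
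\begin{equation}\label{E:MW}
M\le CW,\qquad \cA(p,R(p))\le CW\quad(p\in\p\Omega).
\end{equation}

\subsubsection{Estimating the force by the mass}

\begin{lemma}\label{L:force}
Let $\Gamma$ be an arc of diameter at most $r_0/2$ whose endpoints satisfy $|a-b|\le6\Lambda\min(R(a),R(b))$. Then $|F(\Gamma)|\le CKW$.
\end{lemma}

\begin{proof}
We start at scale $t$. In the chart at $p\in\p\Omega$, the field $X=(0,-\chi(|z|/t))$ satisfies $X\cdot\nu\ge\chi(|z|/t)/\Lambda$. The divergence theorem gives $\int_{\p\Omega}u^2X\cdot\nu\le Ch^{-1}E(p,2t)\le CKM$. Since $|L|\le2u^2-L$, it follows from \eqref{E:crude} that
\begin{equation}\label{E:localL1}
\int_{\p\Omega\cap B(p,t)}|L|\,dS\le CK(M+1).
\end{equation}
By covering, the same bound holds on balls of radius $12\Lambda^2t$.

Use the chart at $a$, reflected if necessary so that $\Gamma$ is the graph over $[0,x_b]$. Put $s=|a-b|/(12\Lambda)$. Then $x_b\ge12s$, $2s\le\min(R(a),R(b))$ and $\Gamma\subset\overline{B(a,12\Lambda^2s)}$. If $s\le t$, we are done by \eqref{E:localL1} and \eqref{E:MW}. So let $s>t$, and fix a unit vector $\omega$.

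Let $\beta$ be smooth on $\R^2\setminus\{0\}$ and homogeneous of degree $0$, with $\beta=1$ where $|y|\le2\Lambda x$ and $\beta=0$ where $|y|\le-2\Lambda x$. Set $G(z)=\beta(z)\,\omega\cdot z$. On the boundary, $\nabla G=\omega$ to the right of $a$ and $\nabla G=0$ to the left. Since $G$ is homogeneous of degree $1$, its Hessian annihilates $z$. Hence
$$D^2G=(\Delta G)\,\Pi,\qquad|\Delta G|\le C/|z|.$$
Let $\eta=\chi(|z|/s)-\chi(|z|/t)$ and $X=\eta\nabla G$. Then
$$T:DX=2\eta\,\Delta G\,|\Pi h\nabla u|^2+\eta\,\Delta G\,L+T\nabla G\cdot\nabla\eta.$$
The integral of the first term is $O(\cA(a,R(a)))$. That of the second is $O(M+1)$ by \eqref{E:Lsmall}, and that of the third is $O(M)$. Combining \eqref{E:R}, \eqref{E:MW} and \eqref{E:localL1}, we get
$$\Big|\int_\Gamma\chi(|z|/s)\,L\,\omega\cdot\nu\,dS\Big|\le CKW.$$
The mirror image of this argument gives the same bound at $b$.

Subtract these two cutoffs from $\mathbf 1_\Gamma$. What remains on the graph is a function $\psi(x)$, supported in $[0,x_b]$, with Lipschitz constant $C/s$. Applying \eqref{E:crude} to $X=\psi(x)\chi(|z|/(12\Lambda^2s))\,\omega$ bounds its contribution by $C(M+1)$.
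\end{proof}

\subsubsection{Closing the estimates}
Let $\Gamma$ be an arc of diameter at most $2\Lambda R_0$, with endpoints $a,b$. If $R(a)=R(b)=R_0$, Lemma \ref{L:force} applies. Otherwise some $c\in\cC$ lies within $6\Lambda R_0$ of both endpoints. Then $|a-c|\le6\Lambda R(a)$ and $|b-c|\le6\Lambda R(b)$. So the lemma applies to the short arcs joining $c$ to $a$ and to $b$, and $F(\Gamma)$ is, up to sign, the sum or difference of their forces. Hence $N\le CKW$. Together with \eqref{E:MW}, this gives
$$W\le R_0^{-1}+C\big(K^{-1}+\epsilon K\big)W.$$
Choose $K$ large and then $\epsilon$ small. Since $W$ is finite, $W\le2/R_0$, and so $M\le C/R_0$. \qed

\subsection{The piecewise-smooth case: Proof of Theorem \ref{T:main}(b)}

Cover $\p\Omega$ by finitely many sets $\Psi^{-1}(B(0,1/2))$, and fix one of them. For $p$ in this set, let $q=\Psi(p)$. Let $S(p)$ be the intersection of those hyperplanes of the chart that contain $q$, with $S(p)=\R^n$ if there are none. Let $d(p)\in(0,\infty]$ be the distance from $q$ to the remaining hyperplanes. Put $R(p)=c\min(1,d(p))$, with $c>0$ small and fixed.

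In $B(p,2R(p))$ the Lipschitz field $Z=(D\Psi)^{-1}(\Psi-q)$ is tangent to $\p\Omega$ almost everywhere. It satisfies $Z-z=O(|z|^2)$ and $DZ-I=O(|z|)$. So $m(z-Z)$ is bounded in $W^{1,\infty}$, and \eqref{E:crude} gives $\cI(p,R(p))\le C$.

We show by induction on $\dim S(p)$ that $E(p,r)/r\le C(1+M/K)$ for $r\ge t$. If $d(p)\ge1$, this is immediate from \eqref{E:mor}; this includes the case of smallest dimension, where $d(p)=\infty$. Otherwise let $H$ be a hyperplane realizing $d(p)$. Let $q'$ be the orthogonal projection of $q$ onto $S(p)\cap H$, and let $p'=\Psi^{-1}(q')$. Then $|q'|\le|q|$ and $\dim S(p')<\dim S(p)$. Also $|q-q'|\le Cd(p)$, because there are only finitely many pairs $(S(p),H)$. Thus $B(p,2r')\subset B(p',Cr')$, and \eqref{E:mor} completes the induction.

By \eqref{E:interior}, $M\le C(1+M/K)$. Now take $K$ large. \qed

\subsection{The H\"older case: Proof of Theorem \ref{T:main}(c)}

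We may assume $\alpha=1/\sqrt2$. Set
$$\sigma=\frac\alpha{1+\alpha}=\sqrt2-1,\qquad\ell_h=h^\alpha,\qquad\text{so that}\quad\ell_h^\sigma=h/\ell_h.$$
Let $d$ be the distance to $\p\Omega$, let $\Omega_\ell=\{d<\ell\}\cap\Omega$, and let $\p_d=\nabla d\cdot\nabla$. Almost everywhere, $-\nabla d$ is the normal at the nearest boundary point. Extend $\nu$ to a $C^\alpha$ field on $\R^n$, mollify at a small scale $\ell$, and normalize near $\p\Omega$. This gives smooth fields $\nu_\ell$, bounded in $C^\alpha$ and of unit length in a fixed neighbourhood of $\p\Omega$, with
$$|D\nu_\ell|\le C\ell^{\alpha-1},\qquad|\nu_\ell+\nabla d|\le C(\ell+d)^\alpha.$$

We begin with boundary layer estimates. For smooth boundaries, the trace bound obtained in the proof holds with $h^{-2/3}$ in place of $\ell_h^{-1}$ \cite{Ta}.

\begin{lemma}\label{L:layer}
For $\ell\ge h$ and $\ell$ sufficiently small,
$$\|h\p_du\|_{L^2(\Omega_\ell)}\le C\max(\ell,\ell_h)^\sigma,\qquad\int_{\Omega_\ell}e\le C\min\Big(1,\frac\ell{\ell_h}\Big),\qquad\int_{\p\Omega}|L|\,dS\le\frac C{\ell_h}.$$
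\end{lemma}

\begin{proof}
For the first bound we may take $\ell\ge\ell_h$. Let $\ell'=\ell^{1/(1+\alpha)}$ and $b(s)=\int_0^s\chi^2(s'/\ell)\,ds'$. Apply \eqref{E:R} to $X=-b(d)\nu_{\ell'}$, which vanishes on $\p\Omega$. We have $|b\,D\nu_{\ell'}|\le C\ell^{2\sigma}$. In $\Omega_{2\ell}$ we also have $|\nu_{\ell'}+\nabla d|\le C\ell^\sigma$. As both vectors have unit length, $-\nu_{\ell'}\cdot\nabla d=1+O(\ell^{2\sigma})$ there. Hence
$$\int_\Omega\chi^2(d/\ell)\big(|h\p_du|^2+L\big)\le C\ell^{2\sigma}.$$
By \eqref{E:G}, $|\int\chi^2(d/\ell)L|\le C(h/\ell)\|\chi(d/\ell)h\p_du\|_{L^2}+Ch$. Since $h/\ell\le\ell^\sigma$ and $h\le\ell^{2\sigma}$, the first bound follows.

It implies $\|\nu_{\ell_h}\cdot\nabla u\|_{L^2(\Omega_{2\ell_h})}\le Ch^{-1}(\ell_h^\sigma+\ell_h^\alpha)\le C/\ell_h$. Apply the divergence theorem to $u^2\chi(d/\ell_h)\nu_{\ell_h}$, and, for $\ell\le\ell_h$, to the product of this field with $\min(d/\ell,1)$. We get
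$$\int_{\p\Omega}u^2\,dS\le C/\ell_h,\qquad\int_{\Omega_\ell}u^2\le C\ell/\ell_h.$$
The last inequality is trivial for $\ell>\ell_h$. Next, \eqref{E:G} with $g=\chi^2(d/\ell)$ gives $\int_{\Omega_\ell}|h\nabla u|^2\le C\int_{\Omega_{2\ell}}u^2+Ch^2$. This proves the second bound. The third follows from $|L|\le2u^2-L$ and \eqref{E:crude} with $X=\chi(d/h)\nu_h$.
\end{proof}

\begin{lemma}\label{L:dual}
The quantity $\cN=\sup\{|\int_{\p\Omega}wL\,dS|:\ \|w\|_{C^\alpha(\p\Omega)}\le1\}$ is bounded independently of $h$ and $u$.
\end{lemma}

\begin{proof}
Note that $\cN<\infty$. Extend $w$ to $C^\alpha(\R^n)$, and let $w^{(\ell)}$ be its mollification at scale $\ell$. Fix a small $\ell_1$, and let $\ell$ run over the numbers $2^{-j}\ell_1\ge h$ with $j\ge1$. With $w_\ell=w^{(\ell)}-w^{(2\ell)}$, we have
$$w=w^{(\ell_1)}+\sum_\ell w_\ell+O(h^\alpha),\qquad|D^kw_\ell|\le C_k\ell^{\alpha-k}.$$
The remainder contributes $O(h^\alpha/\ell_h)=O(1)$ by Lemma \ref{L:layer}.

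Choose smooth $\psi_\ell$ equal to $1$ on $\p\Omega$, supported where $d<\ell$, with $|D^k\psi_\ell|\le C_k\ell^{-k}$. Let $Y_\ell=w_\ell\psi_\ell\nu_\ell$ and $Y=w^{(\ell_1)}\nu_{\ell_1}+\sum_\ell Y_\ell$. Since $\nu_\ell\cdot\nu=1-\frac12|\nu_\ell-\nu|^2$, on the boundary we have
$$w^{(\ell_1)}+\sum_\ell w_\ell=Y\cdot\nu+\tfrac12\Big(w^{(\ell_1)}|\nu_{\ell_1}-\nu|^2+\sum_\ell w_\ell|\nu_\ell-\nu|^2\Big).$$
The bracket has $C^\alpha$ norm $O(\ell_1^\alpha)$, so it contributes at most $C\ell_1^\alpha\cN$. The first term of $Y$ contributes $O(1/\ell_1)$ by \eqref{E:crude}.

For the other terms, put $g_\ell=\nu_\ell\cdot\nabla(w_\ell\psi_\ell)$. Then
$$T:DY_\ell=2\,(\nu_\ell\cdot h\nabla u)\big(\nabla(w_\ell\psi_\ell)\cdot h\nabla u\big)+g_\ell L+O(\ell^{2\alpha-1})\,e.$$
Replacing $\nu_\ell$ by $-\nabla d$ in the first term costs another $O(\ell^{2\alpha-1})e$. Also $|g_\ell|\le C\ell^{\alpha-1}$ and $|\nabla g_\ell|\le C\ell^{\alpha-2}$. So \eqref{E:R}, \eqref{E:G} and Lemma \ref{L:layer} give
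$$\Big|\int_{\p\Omega}L\,Y_\ell\cdot\nu\,dS\Big|\le C\Big(\ell^{\alpha-1}\max(\ell,\ell_h)^\sigma\min(1,\ell/\ell_h)^{1/2}+\frac{h\ell^{\alpha-1}}{\ell_h}+\ell^{2\alpha-1}\Big).$$
The first and third terms have bounded sums over $\ell$, because $\alpha+\sigma>1$ and $\alpha>1/2$. The second sums to $O(h^\alpha/\ell_h)=O(1)$. Thus $\cN\le C/\ell_1+C\ell_1^\alpha\cN$, and we take $\ell_1$ small.
\end{proof}

Now let $p\in\p\Omega$, $R=1$ and $w=m\,z\cdot\nu$. Any two boundary points satisfy $|(z-z')\cdot\nu(z)|\le C|z-z'|^{1+\alpha}$. In particular $|w(z)|\le C|z|^\alpha$. If $\varrho=|z-z'|\le|z|/2$, then also
$$|w(z)-w(z')|\le C\big(\varrho|z|^{\alpha-1}+\varrho^{1+\alpha}|z|^{-1}+\varrho^\alpha\big)\le C\varrho^\alpha.$$
Hence $\|w\|_{C^\alpha}\le C$, uniformly in $p$ and $r$, and Lemma \ref{L:dual} gives $\cI(p,1)\le C$. By Lemma \ref{L:mor}, $M\le C(1+M/K)$. Taking $K$ large completes the proof of Theorem \ref{T:main}. \qed

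\begin{proof}[Proof of Corollary \ref{C:sup}]
Let $h=\lambda^{-1}$ and $\|u\|_{L^2}=1$. Write $u=e^{h^2\Delta}v$, where $v$ has the same frequencies. Then $\|v\|_{L^2}\le e^4$ and $\|(h^2\Delta+1)v\|_{L^2}\le3h\|v\|_{L^2}$. On a bounded Lipschitz domain, the Neumann heat kernel at time $h^2\le1$ is at most $Ch^{-n}e^{-c|x-y|^2/h^2}$ \cite[Theorem 3.2.9]{Da}. By Cauchy--Schwarz and Theorem \ref{T:main},
$$|u(p)|\le Ch^{-n}\sum_{j\ge1}e^{-c(j-1)^2}(jh)^{n/2}(jh)^{1/2}\le Ch^{(1-n)/2}.\qedhere$$
\end{proof}

\section{One point concentration on rough domains}

The idea is to choose the wave first and the boundary second. We take a localized packet of whispering gallery waves, which nearly satisfies the Neumann condition on a circle. We then corrugate the circle, with period half a wavelength, so as to cancel the error.

\subsection{Trapped surface waves}

Let $\epsilon$ be small. The conformal map $\mathcal F(\zeta)=(e^{i\epsilon^3\zeta}-1)/(i\epsilon^3)$, $\zeta=x+iy$, sends the real axis to a circle of curvature $\epsilon^3$. It transforms the equation $\Delta u+u=0$ into
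\begin{equation}\label{E:conf}
\Delta U+e^{-2\epsilon^3y}U=0.
\end{equation}
We write $\langle x\rangle=(1+x^2)^{1/2}$.

\begin{lemma}\label{L:wave}
Fix an integer $J\ge2$. For small $\epsilon$ and $\epsilon^2\le\gamma\le\epsilon$, there are a smooth real function $\varphi(x)$ and a smooth real solution $U$ of \eqref{E:conf} in $y\ge0$ such that, with constants depending only on $J$:
\begin{enumerate}
\item $|\varphi-\gamma^{1/2}|+|\varphi'|+|\varphi''|\le C\gamma$;
\item $|U|+|\nabla U|\le C\langle\epsilon\gamma x\rangle^{-J}e^{-c\epsilon y}$, and $U\ge c$ on $[0,1]^2$;
\item $|U_y-\varphi'U_x|\le C\gamma^J$ on the curve $y=\varphi(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: separated solutions.}
Let $q$ be smooth and bounded on $[0,\infty)$, and suppose that $\Re\int(|g'|^2+q|g|^2)\ge c\|g\|_{H^1}^2$ for $g\in H^1_0$. Then $P''=qP$ has a unique $H^1$ solution with $P(0)=1$, and
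$$|P(y)|\le C\big(1+\sup\nolimits_{[0,1]}|q|\big)e^{-c'y},$$
where $C$ and $c'>0$ depend only on $c$. To see this, subtract a cutoff, apply the Lax--Milgram lemma, and test with a truncated exponential weight. The solution is holomorphic in any parameter in which $q$ is. Let $P(\xi,y)$ be the solution for $q=\xi^2-e^{-2\epsilon^3y}$, so that $e^{i\xi x}P$ solves \eqref{E:conf}. We use it in two ranges of $\xi$.

First, let $\xi$ be complex and within $1/20$ of the real set $\{|\xi|\ge6/5\}$. Then $\Re q\ge1/4$. The number $Q(\xi)=-P_y(\xi,0)=\int(|P_y|^2+q|P|^2)\,dy$ has real part at least $c$. By the equation and Cauchy's estimates, for real $|\xi|\ge6/5$,
\begin{equation}\label{E:high}
|\p_\xi^k\p_y^j(P/Q)|\le C_{jk}\langle\xi\rangle^{m_j}e^{-cy},
\end{equation}
with exponents $m_j$ independent of $k$.

Second, in the variable $Y=\epsilon y$ the equation reads
$$P_{YY}=\big(V_\epsilon+\epsilon^{-2}(\xi^2-1)\big)P,\qquad V_\epsilon=\epsilon^{-2}(1-e^{-2\epsilon^2Y}).$$
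As $\epsilon\downarrow0$, $V_\epsilon$ increases to $2Y$. So the lowest Neumann and Dirichlet eigenvalues of $-\p_Y^2+V_\epsilon$ converge to those of $-\p_Y^2+2Y$, which are distinct. Let $E_\epsilon$ be the lowest Neumann eigenvalue, and put $\xi_0=(1-\epsilon^2E_\epsilon)^{1/2}$. The coercivity condition then holds uniformly, in the variable $Y$, on a complex disc $|\xi-\xi_0|\le c_0\epsilon^2$. On this disc $|P|+|P_Y|\le Ce^{-cY}$, and $P_Y(\xi_0,0)=0$.

Take $\xi=\xi_0+\epsilon\gamma\theta$ with $|\theta|\le c_0$. The Schwarz lemma gives $P_y(\xi,0)=O(\gamma)$. For $0\le y\le1$ the equation gives $P_{yy}=O(\epsilon^2)=O(\gamma)$, and likewise for higher derivatives. Hence
\begin{equation}\label{E:low}
\p_y^j\big(P(\xi_0+\epsilon\gamma\theta,y)-1\big)=O(\gamma),\qquad|\theta|\le c_0,\quad0\le y\le1,\quad j\ge0.
\end{equation}

\textbf{Step 2: the first approximation.}
Let $\psi\ne0$ be a real Schwartz function with Fourier support in $[-c_0/8,c_0/8]$, and let $A=\psi^2*\langle\cdot\rangle^{-J}$. Then $A$ is comparable to $\langle\cdot\rangle^{-J}$, satisfies $|A^{(k)}|\le C_kA$, and has Fourier support in $[-c_0/4,c_0/4]$. Put $a(x)=A(\epsilon\gamma x)$.

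Write $g=O_a(\gamma^s)$ if each derivative of $g$, including $g$ itself, is $O(\gamma^sa(x))$. For functions of $(x,y)$ this is required on $0\le y\le1$. Since $a(x-x')\le C\langle x'\rangle^Ja(x)$, this class is preserved by Fourier multipliers whose symbols have all derivatives $O(\langle\xi\rangle^m)$ for a fixed $m$. Indeed, such a multiplier is a differential operator followed by convolution with a rapidly decreasing kernel. Define
$$U_0=\Re P(D_x,y)\big(e^{i\xi_0x}a\big).$$
The same kernel argument, in the variable $\epsilon\gamma x$ and with Cauchy's estimates in $\theta$, shows that $U_0$ has the decay in (2). By \eqref{E:low} it also shows that $U=U_0$ satisfies
\begin{equation}\label{E:shape}
U=a(x)\cos\xi_0x+O_a(\gamma).
\end{equation}

\textbf{Step 3 (induction).}
Suppose that $U$ is a solution satisfying \eqref{E:shape}, and that $\varphi-\gamma^{1/2}$ and all its derivatives are $O(\gamma)$. Suppose also that the error
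$$g(x)=(U_y-\varphi'U_x)(x,\varphi(x))$$
is $O_a(\gamma^s)$ for some $s\ge1$. This holds with $s=1$ for $U=U_0$ and $\varphi=\gamma^{1/2}$. We improve $s$ to $s+\frac12$.

Choose a real $\beta\in C_c^\infty((-\frac12,\frac32))$ with $\beta(\xi)+\beta(-\xi)=1$ for $|\xi|\le\frac54$, and let $g_+=\beta(D_x)g$. The spectrum of $e^{i\xi_0x}g_+$ is bounded away from $0$. So there is $G=O_a(\gamma^s)$ with $G'=2i\xi_0^{-1}e^{i\xi_0x}g_+$. The function
$$g^\sharp=g+2\xi_0(\Re G')\sin\xi_0x=(g-2\Re g_+)+2\Re(e^{2i\xi_0x}g_+)$$
has spectrum in $\{|\xi|\ge\frac54\}$. Set
$$\tilde\varphi=2\Re G/a,\qquad V=(P/Q)(D_x,y)\,g^\sharp.$$
Then $\tilde\varphi$ and all its derivatives are $O(\gamma^s)$. By \eqref{E:high}, $V$ is a real solution of \eqref{E:conf} that is $O_a(\gamma^s)$ and has the decay in (2). Moreover $V_y(x,0)=-g^\sharp$.

Replace $(U,\varphi)$ by $(U+V,\varphi+\tilde\varphi)$. By \eqref{E:shape}, $U_x=-\xi_0a\sin\xi_0x+O_a(\gamma)$ and $U_{yy},U_{xy}=O_a(\gamma)$. Also $a'/a=O(\gamma)$, and the new curve has height $O(\gamma^{1/2})$. So the new error is
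$$g+V_y(x,0)+\xi_0a\tilde\varphi'\sin\xi_0x+O_a(\gamma^{s+1/2})=O_a(\gamma^{s+1/2}).$$
After $2J$ steps we have (3). The lower bound in (2) follows from \eqref{E:shape}.
\end{proof}

\subsection{The construction of the domain: Proof of Theorem \ref{T:counter}}

Fix a smooth bounded domain that coincides with $\{y>0\}$ in $B(0,1)$. For $\Phi$ supported in $[0,\frac14]$ with $|\Phi'|\le1$, let $\Omega[\Phi]$ be the result of replacing $\{y>0\}$ by $\{y>\Phi(x)\}$ in this ball. We shall choose numbers $\frac14=r_0>r_1>\cdots\to0$ and functions $\Phi_k\in C_c^\infty((r_k,r_{k-1}))$ with $\|\Phi_k\|_{C^{1,\alpha}}\le2^{-k}$. Then we take $\Omega=\Omega[\sum\Phi_k]$ and $p_0=0$.

Suppose that $r_{k-1}$ and $\Phi_1,\dots,\Phi_{k-1}$ have been chosen. Fix $\alpha'\in(\alpha,2/3)$ with $\alpha'-\alpha<1/k$, and put
$$\delta'=\frac{2-3\alpha'}{2+\alpha'},\qquad\tau=\frac{\delta'(\alpha'-\alpha)}4.$$
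For a small parameter $h$, let
$$\gamma=h^{\alpha'},\qquad\epsilon=\gamma^{(2-\alpha')/(2+\alpha')},\qquad\ell=h^{\delta'-\tau},\qquad D=h^{\delta'-2\tau}.$$
Then $\epsilon^2\le\gamma\le\epsilon$, and direct computation gives
\begin{equation}\label{E:param}
\epsilon\gamma\,\ell/h=h^{-\tau},\qquad(\epsilon^3/h)\,\ell^{1-\alpha}\le h^{3\tau}.
\end{equation}
Below, $o(1)$ refers to $h\to0$ with $k$ fixed. We take $h$ so small that $4D<r_{k-1}$.

\subsubsection{A family of domains with quasimodes}
Use coordinates $z$ centred at the point $(3D,0)$. Apply Lemma \ref{L:wave} with $J$ large, and transplant by $z=h\mathcal F(\zeta)$. For $|\zeta|\le10\ell/h$ we have $\mathcal F'=1+o(1)$, by \eqref{E:param}. The image of the curve $y=\varphi(x)$ has tangent angle $\epsilon^3x+\arctan\varphi'(x)$. Hence this image is the graph of a function $\Phi_\circ$ on $[-2\ell,2\ell]$. The function $\Phi_*(x)=\chi(|x|/\ell)\Phi_\circ(x)$ satisfies
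$$\|\Phi_*\|_{C^{1,\alpha}}\le C\big((\epsilon^3/h)\ell^{1-\alpha}+\gamma h^{-\alpha}\big)=o(1).$$
For $0\le s\le1$, let $\Omega^s$ be the domain obtained by adding the dilate $e^s\Phi_*(e^{-s}x)$, centred at $3D$, to $\Phi_1+\dots+\Phi_{k-1}$. Let $0=\mu_1(s)<\mu_2(s)\le\cdots$ be its Neumann eigenvalues.

On $\Omega^0$ put $v=\chi(2|z|/\ell)\,U(\mathcal F^{-1}(z/h))$, and on $\Omega^s$ put $v_s(z)=v(e^{-s}z)$. Then $\|v_s\|_{L^2}\ge ch$. Where the cutoff varies, $U$ and $\nabla U$ are $O(h^{\tau J})$, by \eqref{E:param} and Lemma \ref{L:wave}(2). The error in the boundary condition is $O(h^{\alpha'J-1})$. So for $J$ large enough, Green's formula and the trace inequality give
$$\Big|\int_{\Omega^s}\big(\nabla v_s\cdot\nabla w-\mu^*(s)\,v_sw\big)\Big|\le h^5\|v_s\|_{L^2}\|w\|_{H^1},\qquad\mu^*(s)=e^{-2s}h^{-2},$$
for all $w\in H^1(\Omega^s)$. Expanding $v_s$ in eigenfunctions, we find $j$ with $|\mu_j(s)-\mu^*(s)|\le h^5(1+\mu_j(s))^{1/2}$. Thus the sets
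$$S_j=\{s:\ |\vartheta_j(s)|\le h^5\},\qquad\vartheta_j=\log(\mu_j/\mu^*),\quad j\ge2,$$
cover $[0,1]$. The domains $\Omega^s$ are uniformly bi-Lipschitz images of one smooth domain. By the min-max principle and Weyl's law, only $O(h^{-2})$ of the $S_j$ are non-empty.

\subsubsection{From quasimodes to eigenfunctions}
Choose a smooth radial function $0\le\eta\le1$, equal to $1$ for $|z|\le10\ell$ and to $0$ for $|z|\ge D$, with $|z||\nabla\eta|\le C/\log(D/\ell)=o(1)$. The time-$s$ flow of $X=\eta z$ maps $\Omega^0$ onto $\Omega^s$. Pulling back the quadratic forms shows that each $\vartheta_j$ is Lipschitz. By first-order perturbation theory \cite{Ka}, the right derivatives of the eigenvalues equal to $\mu=\mu_j(s)$ are the eigenvalues of the form
$$\phi\longmapsto-\int_{\Omega^s}\Big(2\,DX\,\nabla\phi\cdot\nabla\phi+\dv X\,(\mu\phi^2-|\nabla\phi|^2)\Big)$$
on the eigenspace.

For almost every $s$ all the $\mu_j$ are differentiable. At such $s$, equal eigenvalues have equal derivatives, because they are ordered. So the form takes the value $\mu_j'(s)$ on \emph{every} normalized eigenfunction $\phi$ for $\mu_j(s)$. Since $DX=\eta I+o(1)$, we get
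\begin{equation}\label{E:had}
\vartheta_j'(s)=2-2\int_{\Omega^s}\eta\phi^2+o(1).
\end{equation}

Suppose that, for every $j$, we had $\vartheta_j'>h$ almost everywhere on $S_j$. Integrating the derivative of $\vartheta_j$ truncated at $\pm h^5$ would give $|S_j|\le2h^4$. The $S_j$ would then have total measure $O(h^2)$, which is impossible. Hence there are $j$ and $s\in S_j$ at which \eqref{E:had} holds and $\vartheta_j'(s)\le h$. If $h$ is small enough, every normalized eigenfunction of $\Omega^s$ with eigenvalue $\mu_j(s)$ therefore has mass greater than $1-1/k$ in $B(p_0,4D)$. Fix such an $h$, with $h\le1/k$, and let $\Phi_k$ be the corresponding dilate of $\Phi_*$. Its $C^{1,\alpha}$ norm is at most $2^{-k}$ for small $h$.

\subsubsection{Passing to the limit}
Suppose we add to the boundary function of $\Omega^s$ any $\Phi$ supported in $[0,r]$ with $|\Phi'|\le1$. The new domain is the image of $\Omega^s$ under
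$$(x,y)\mapsto\big(x,\ y+\Phi(x)\chi(|y|/(Cr))\big).$$
This map is uniformly bi-Lipschitz and is the identity outside a ball of radius $O(r)$. As $r\to0$, the coefficients of the pulled-back forms stay bounded and uniformly elliptic, and they converge almost everywhere. By min-max and the compactness of $H^1\subset L^2$, the $j$-th eigenvalue converges to $\mu_j(s)$, and normalized $j$-th eigenfunctions converge in $L^2$, along subsequences, to eigenfunctions for $\mu_j(s)$.

We may therefore choose $r_k<D$ so that the following holds for every such $\Phi$ with $r=r_k$. The new domain has a normalized eigenfunction with mass greater than $1-2/k$ in $B(p_0,4D)$, whose eigenvalue $h_k^{-2}$ satisfies $h/2\le h_k\le3h$. This completes the inductive step.

In particular, the last statement applies to $\Phi=\sum_{i>k}\Phi_i$, that is, to $\Omega$ itself. As $k\to\infty$, the exponent $\delta'-2\tau$ in the definition of $D$ tends to $(2-3\alpha)/(2+\alpha)$. So for each smaller $\delta$ we have $4D\le h_k^\delta$ for all large $k$. This proves Theorem \ref{T:counter}. \qed

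\begin{thebibliography}{BFM}

\bibitem[BFM]{BFM} M. D. Blair, G. A. Ford and J. L. Marzuola, $L^p$-bounds on spectral clusters associated to polygonal domains, \emph{Rev. Mat. Iberoam.} 34 (2018); arXiv:1504.00079.

\bibitem[CT1]{CT1} H. Christianson and J. A. Toth, Small-scale mass estimates for Neumann eigenfunctions: piecewise smooth planar domains, arXiv:2309.10875. See also arXiv:2012.15237.

\bibitem[CT2]{CT2} H. Christianson and J. A. Toth, Non-concentration estimates for Laplace eigenfunctions on compact $C^\infty$ manifolds with boundary, arXiv:2412.17935.

\bibitem[Da]{Da} E. B. Davies, \emph{Heat kernels and spectral theory}, Cambridge University Press, 1989.

\bibitem[GH]{GH} S. Gomes and A. Hassell, Semiclassical scarring on tori in KAM Hamiltonian systems, \emph{J. Eur. Math. Soc.} 24 (2022).

\bibitem[Gr]{Gr} D. Grieser, Uniform bounds for eigenfunctions of the Laplacian on manifolds with boundary, \emph{Comm. Partial Differential Equations} 27 (2002), 1283--1299.

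\bibitem[Ha]{Ha} A. Hassell, Ergodic billiards that are not quantum unique ergodic, \emph{Ann. of Math.} 171 (2010), 605--618.

\bibitem[JK]{JK} D. Jerison and C. Kenig, The Neumann problem on Lipschitz domains, \emph{Bull. Amer. Math. Soc.} 4 (1981), 203--207.

\bibitem[Ka]{Ka} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem[Mo]{Mo} C. S. Morawetz, Time decay for the nonlinear Klein--Gordon equation, \emph{Proc. Roy. Soc. London A} 306 (1968), 291--296.

\bibitem[PV]{PV} B. Perthame and L. Vega, Morrey--Campanato estimates for Helmholtz equations, \emph{J. Funct. Anal.} 164 (1999), 340--355.

\bibitem[PE]{PE} R. Porter and D. V. Evans, Rayleigh--Bloch surface waves along periodic gratings and their connection with trapped modes in waveguides, \emph{J. Fluid Mech.} 386 (1999), 233--258.

\bibitem[So1]{So1} C. D. Sogge, Eigenfunction and Bochner--Riesz estimates on manifolds with boundary, \emph{Math. Res. Lett.} 9 (2002), 205--216.

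\bibitem[So2]{So2} C. D. Sogge, Localized $L^p$-estimates of eigenfunctions: a note on an article of Hezari and Rivi\`ere, \emph{Adv. Math.} 289 (2016), 384--396.

\bibitem[Ta]{Ta} D. Tataru, On the regularity of boundary traces for the wave equation, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 26 (1998), 185--206.

\bibitem[Ve]{Ve} G. Verchota, Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains, \emph{J. Funct. Anal.} 59 (1984), 572--611.

\end{thebibliography}

\end{document}
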